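\documentclass[oneside,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcQ}{\mathcal{Q}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assum}{Assumption}

\begin{document}

\title{Kinks and the loss of recurrence in long-wavelength FPUT solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Numerical experiments and soliton heuristics indicate that a Fermi-Pasta-Ulam-Tsingou (FPUT) chain of \(N\) springs, started in its lowest mode, returns to that mode after a time of order \(hN^3\). Here \(h\) is the effective dispersion in the Korteweg-de Vries (KdV) or modified KdV (mKdV) modulation equation. We determine the motion of the \(\alpha\)-chain and of the soft \(\beta\)-chain in the limit \(N\to\infty\) followed by \(h\to0\), and find that this recurrence disappears. There is no recurrence, even a partial one, before time \(h^{-K}N^3\) for any \(K\), although there is one before time \(e^{C/h}N^3\). The \(\alpha\)-chain empties every fixed mode. The soft \(\beta\)-chain forms kink-antikink pairs and vibrates like a plucked string, and its first mode keeps the fraction \(64/\pi^4\) of the energy. These statements follow from a zero-dispersion limit for the periodic KdV and defocusing mKdV equations that is uniform over all polynomial time scales.
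\end{abstract}

\maketitle

\section{Introduction}

The Fermi-Pasta-Ulam-Tsingou (FPUT) experiment follows a chain of \(N\) springs with fixed ends,
\begin{equation}\label{chain}
	\ddot y_n=V'(y_{n+1}-y_n)-V'(y_n-y_{n-1}),\quad 0<n<N,\qquad y_0=y_N=0,
\end{equation}
which is released from rest in its lowest mode:
\begin{equation}\label{data}
	y_n(0)=A\sin(\epsilon n),\qquad \dot y_n(0)=0,\qquad \epsilon=\pi/N.
\end{equation}
The energy was expected to spread over all the modes, but it was seen to return almost entirely to the first one \cite{fput}. We study this recurrence for \(A>0\) and the potentials
\begin{equation}\label{potential}
	V(r)=\frac12r^2-\frac{r^{p+1}}{2p(p+1)},\qquad p=2,3.
\end{equation}
Up to scaling and reflection, \(p=2\) is the general \(\alpha\)-chain and \(p=3\) is the general \(\beta\)-chain with \(\beta<0\). For long waves of small amplitude, the strain splits into two counter-propagating waves whose profile solves
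\begin{equation}\label{modulation}
	\partial_\tau g=6g^{p-1}\partial_xg-h^2\partial_x^3g,\qquad x\in\R/2\pi\Z,
\end{equation}
with \(g(x,0)=\cos x\). This is the KdV equation for \(p=2\) and the defocusing mKdV equation for \(p=3\). The effective dispersion \(h\) and the slow time \(\tau\) are given by
\begin{equation}\label{scaling}
	a=A\sin\frac\epsilon2,\qquad h^2=\frac{\epsilon^2}{a^{p-1}},\qquad \tau=\frac{\epsilon^3t}{24h^2}.
\end{equation}

The accepted explanation of the recurrence for small \(h\) goes back to Zabusky and Kruskal \cite{zk}. The cosine breaks into a number of solitons of order \(1/h\), whose speeds are close to an arithmetic progression. They should therefore line up again when \(\tau\) is of order \(1/h\), that is, when \(t\) is of order \(hN^3\). For the \(\alpha\)-chain this law was derived by Toda \cite{toda} and tested numerically in \cite{lgl}. A WKB study of the underlying spectral problem is given in \cite{dbt}.

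Pace, Reiss and Campbell \cite{prc} found the same law for the \(\beta\)-chain. For large \(N\) their data depend only on \(S=E\beta N\), where \(E\) is the energy; in our notation \(|S|\sim\pi^2/(6h^2)\). For \(\beta<0\) they fit the recurrence time by \(0.3078\,|S|^{-1/2}N^3\). They also report that the background seems to turn into a traveling kink-antikink pair, and that nearly \(70\%\) of the energy stays in the first mode. In discussing \(\beta>0\), they note that the recurrence weakens when there are more solitons.

Rigorous work has concentrated on the passage from the lattice to the modulation equation; see \cite{sw}, and \cite{bp} for a ring. On the infinite lattice the approximation has been extended by a logarithmic factor in time \cite{kp,hj}. Norton and Wayne \cite{nw}, motivated by the kinks seen in \cite{prc}, did this for non-localized solutions of the defocusing mKdV equation and deduced the meta-stability of a single kink. For \eqref{modulation} itself, solutions of the KdV equation are almost periodic in time \cite{mt}, and Venakides \cite{ven} extended the Lax-Levermore theory \cite{ll} of the limit \(h\to0\) to periodic data at fixed \(\tau\). As far as we know, no earlier theorem describes this limit at the predicted recurrence time, or shows that the data \eqref{data} produce kinks.

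This paper proves two theorems. The first, Theorem~\ref{thm:pde}, gives the weak limit of the solution of \eqref{modulation} as \(h\to0\), uniformly for \(1\ll\tau\le h^{-K}\), where \(K\) is arbitrary. It applies to every analytic profile whose spectral problem has a single non-degenerate well per period. For the KdV equation the limit is a constant. For the mKdV equation it is a traveling square wave whose height is the mean of \(|g(\cdot,0)|\). The same picture is seen at most times in any long time window, however late. The initial profile does come back before \(\tau=e^{C/h}\).

The second, Theorem~\ref{thm:lattice}, carries this over to the chain, with \(N\to\infty\) first. The recurrence time is larger than \(h^{-K}N^3\) for every \(K\), so the law of Zabusky, Kruskal and Toda is asymptotically false. For \(h^2N^3\ll t\le h^{-K}N^3\) the soft \(\beta\)-chain moves like a linear string plucked at its midpoint to the height \(A\), and the corners of the string are the kinks. Its odd modes hold the fractions
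\[
	\frac{64}{\pi^4k^2},\qquad k=1,3,5,\dots,
\]
of the energy. For \(k=1\) this is \(65.7\%\), close to the figure observed in \cite{prc}.

We use the description of the Abel map by harmonic measures, as in Sodin and Yuditskii \cite{sy}. The limiting equation for the soliton speeds is the dispersion relation of a soliton gas, introduced by El \cite{el} and studied by potential theory in \cite{kt}. Relation \eqref{cell} below is a periodic analogue of the scattering relation that Aggarwal \cite{agg} proved for the Toda lattice in thermal equilibrium. Our main new steps are to show that the exact speeds depend smoothly, but never polynomially, on the soliton index, and that equidistributed phases force a spatially uniform state.

In Section~\ref{sec:ansatz} we reduce the chain to \eqref{modulation}. In Section~\ref{sec:setup} we describe the spectrum of the Lax operator and attach a phase and a speed to each soliton. Section~\ref{sec:estimates} contains the estimates on these phases and speeds. The limit of \eqref{modulation} is found in Section~\ref{sec:limit}, and we return to the chain in Section~\ref{sec:kinks}. The more routine lemmas are proved in Appendix~\ref{sec:appendix}.

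\section{Counter-Propagating Waves on a Finite Chain}\label{sec:ansatz}

Extend \(y_n\) to an odd, \(2N\)-periodic sequence. It solves the equations of motion on a ring of \(2N\) sites, and \(\ell^2\) norms are taken over this ring. Let \(r_n=y_{n+1}-y_n\) be the strain. Let \(g\) be the smooth global solution of \eqref{modulation} with \(g(x,0)=\cos x\), and set
\[
	g_\pm(x,t)=g(\pm x-\epsilon\bar ct,\tau),\qquad
	\bar c=\begin{cases}1,&p=2,\\ 1-\epsilon^2/(8h^2),&p=3.\end{cases}
\]
For \(p=3\), each wave is slowed by the mean square of the other. The following lemma is a version for the ring of the approximation theorems in \cite{sw,bp,nw}.

\begin{lem}\label{lem:lattice}
	Fix \(h>0\) and \(\tau_0>0\), and for each \(N\) determine \(A\) from \eqref{scaling}. There is a \(C>0\) such that, for all large \(N\), the solution of \eqref{chain}--\eqref{potential} exists for \(0\le\tau\le\tau_0\) and satisfies
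	\[
		\big\|r_n-a(g_++g_-)\big(\epsilon(n+\tfrac12),t\big)\big\|_{\ell^2}
		+\big\|\dot y_n-a(g_--g_+)(\epsilon n,t)\big\|_{\ell^2}\le Ca\epsilon^{3/2}.
	\]
\end{lem}

The proof is in Appendix~\ref{sec:appendix}. Our analysis of \eqref{modulation} uses only the following properties of the cosine.

\begin{assum}\label{assum:profile}
	The initial profile \(g_0=g(\cdot,0)\) is real analytic, \(2\pi\)-periodic and independent of \(h\), and has exactly two critical points per period. If \(p=2\), its minimum is non-degenerate. If \(p=3\), then \(g_0(x+\pi)=-g_0(x)\).
\end{assum}

We write \(\langle f\rangle\) for the mean of a periodic function. When \(\langle f\rangle=0\) we put
\[
	\|f\|_*=\sup_{x<x'}\Big|\int_x^{x'}f\Big|.
\]
For families of mean zero that are bounded in \(L^2\), convergence in this norm is the same as weak convergence.

\section{Setup of the Spectral Problem}\label{sec:setup}

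We treat both equations with one Lax operator. Equation \eqref{modulation} is unchanged when \(x\), \(\tau\) and \(h\) are divided by the same constant. If \(p=2\), we divide by \(2\pi\), so that \(g\) has period \(1\), and set
\[
	q^*(x,\tau)=g(x-6m\tau,\tau)-m,\qquad m=\min g_0,\qquad W=g_0-m.
\]
If \(p=3\), we divide by \(\pi\), so that \(g(x+1,\tau)=-g(x,\tau)\), and use the Miura map:
\[
	q^*=g^2+h\partial_xg,\qquad W=g_0^2.
\]
In both cases \(q^*\) is a \(2\)-periodic solution of \(\partial_\tau q=6q\partial_xq-h^2\partial_x^3q\), and \(q^*(\cdot,0)=W+\mcO(h)\). The function \(W\) is analytic and \(1\)-periodic. In each period its only critical points are a maximum, with value \(M\), and a non-degenerate minimum, with value \(0\). We translate so that \(W(0)=0\).

The KdV equation is the compatibility condition for
\begin{equation}\label{lax}
	L\psi:=-h^2\partial_x^2\psi+q\psi=\lambda\psi,\qquad
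	\partial_\tau\psi=(2q+4\lambda)\partial_x\psi-(\partial_xq)\psi.
\end{equation}
Let \(\Delta(\lambda)\) be the trace of the monodromy matrix of \(L\) over \([0,2]\). The spectrum \(\Sigma=\Delta^{-1}[-2,2]\) of \(L\) on \(L^2(\R)\) does not depend on \(\tau\). It is a union of bands, each mapped monotonically onto \([-2,2]\) by \(\Delta\).

For \(q^*\), every second gap between the bands is closed. If \(p=2\), the monodromy matrix is a square, so \(\Delta\ge-2\) and the odd gaps are closed. If \(p=3\), then \(L=(h\partial_x+g)(-h\partial_x+g)\ge0\). For \(\lambda=z^2>0\) the equation \(L\psi=\lambda\psi\) is equivalent to
\[
	h\partial_x\vec\psi=\begin{bmatrix}g&z\\-z&-g\end{bmatrix}\vec\psi .
\]
Conjugation by \(J=\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]\) changes the sign of \(g\) in this system. If \(X\) is its transfer matrix over \([0,1]\), the monodromy matrix is therefore \(JXJ^{-1}X=-(JX)^2\). Hence \(\Delta\le2\) for \(\lambda>0\), and the even gaps are closed.

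It is convenient to have only finitely many open gaps. For a fixed mean, the Birkhoff map of the KdV equation is a homeomorphism from each Sobolev space \(H^k\) onto a weighted \(\ell^2\) space, and a coordinate vanishes exactly when the corresponding gap is closed \cite{kappeler}. By truncating the Birkhoff coordinates of \(q^*(\cdot,0)\), we obtain finite-gap solutions for which the closed gaps stay closed. For fixed \(h\) they converge to \(q^*\) in every \(C^k\), uniformly on bounded time intervals.

\begin{assum}\label{assum:gap}
	For each \(h\), the solution \(q\) is one of these truncations, and \(\|q(\cdot,0)-q^*(\cdot,0)\|_{C^{20}}\le e^{-1/h}\).
\end{assum}

Both assumptions are in force from now on, and \(L\) and \(\Sigma\) refer to \(q\). We use the following facts about real finite-gap solutions; see \cite[Chapter 1]{gh}.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
	\item Write \(\Sigma=[b_0,\infty)\setminus\bigcup_k(a_k,b_k)\), a union over the open gaps in increasing order. Each \([a_k,b_k]\) contains one Dirichlet eigenvalue \(\mu_k(x,\tau)\) of \(L\) on \([x,x+2]\), and it is continuous in \((x,\tau)\). It carries a sign \(\sigma_k(x,\tau)=\pm1\), which is locally constant while \(\mu_k\in(a_k,b_k)\). At the endpoints we choose the sign arbitrarily.
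	\item For \(\lambda\notin\Sigma\), let \(\psi_\pm\) solve \eqref{lax}, decay as \(x\to\pm\infty\), and equal \(1\) at \((0,0)\). Then \(\psi_-/\psi_+\) is meromorphic in \(\C\setminus\Sigma\), and its modulus extends continuously to \(\Sigma\) with the value \(1\). Its divisor is \(\sum\sigma_k(0,0)[\mu_k(0,0)]-\sum\sigma_k(x,\tau)[\mu_k(x,\tau)]\), with points of \(\Sigma\) omitted. As \(\lambda\to\infty\),
	\[
		\Phi(x,\tau,\lambda):=\frac h2\log|\psi_-/\psi_+|=\re\big[(x+4\lambda\tau)\sqrt{-\lambda}\,\big]+o(1).
	\]
	\item Put \(R=\frac h2\partial_x\log(\psi_-/\psi_+)\). The kernel of \((L-\lambda)^{-1}\) equals \(1/(2hR)\) on the diagonal, and
	\begin{equation}\label{trace}
		R=\sqrt{b_0-\lambda}\,\exp\int\frac{\xi(s)\,ds}{s-\lambda},\qquad q=b_0+2\int\xi(s)\,ds.
	\end{equation}
	Here \(\xi=-\frac12\) on each \((a_k,\mu_k)\), \(\xi=\frac12\) on each \((\mu_k,b_k)\), and \(\xi=0\) elsewhere.
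\end{enumerate}
From \eqref{lax} we get
\begin{equation}\label{dPhi}
	\partial_x\Phi=\re R,\qquad \partial_\tau\Phi=\re[(2q+4\lambda)R].
\end{equation}

Let \(\gamma_h\) and \(\Gamma_h\) be the continuous functions on \(\C\) that are harmonic off \(\Sigma\), vanish on \(\Sigma\), and satisfy
\[
	\gamma_h=\re\sqrt{-\lambda}+\mcO(1),\qquad \Gamma_h=4\re\big(\lambda\sqrt{-\lambda}\,\big)+\mcO(1)\qquad\text{as }\lambda\to\infty .
\]
Each is found by solving a Dirichlet problem with compactly supported data. For a difference \(F\) of subharmonic functions of \(\lambda\), we write \(\mm[F]=\frac1{2\pi}\nabla^2F\) for its Riesz measure. The function \(\gamma_h=\frac12\int_0^2\re R\,dx\) is \(h\) times the Lyapunov exponent, so \(\mm[\gamma_h]\) is positive and gives mass \(h/2\) to each band. The classical limits of \(\gamma_h\) and of its Riesz measure are given by
\[
	\gamma(\lambda)=\int_0^1\re\sqrt{W-\lambda}\,dx,\qquad
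	\nu(\lambda)=\frac1\pi\int_0^1\sqrt{(\lambda-W)_+}\,dx,\qquad \mm[\gamma]=d\nu .
\]
The function \(\gamma\) is continuous on \(\C\) and vanishes exactly on \([M,\infty)\). The function \(\nu\) is H\"older continuous on \(\R\). The substitution \(W=\lambda s^2\) shows that \(\nu|_{[0,M)}\) continues analytically to a neighborhood of \([0,M)\), and that \(\nu'>0\) on \([0,M)\).

Let \(B_0,B_1,\dots\) be the bounded components of \(\Sigma\) from left to right, and let \(\lambda_j\) be the midpoint of \(B_j\). Below \(M\), each component represents one soliton. For \(p=3\), the component \(B_0\) represents the kink. Unless we say otherwise, limits are taken as \(h\to0\), and estimates that involve \(j\) are uniform for \(\lambda_j\le M'\), for each fixed \(M'<M\). The positive constants \(c\) and \(C\) do not depend on \(h\), \(x\) or \(\tau\).

\begin{lem}\label{lem:spectrum}\leavevmode
	\begin{enumerate}[label=\textup{(\alph*)}]
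		\item For \(\lambda\notin[0,\infty)\) we have \(R(x,0,\lambda)\to\sqrt{W(x)-\lambda}\), uniformly in \(x\). The functions \(\gamma_h\ge0\) are locally uniformly bounded, they converge to \(\gamma\) locally uniformly off \([0,\infty)\), and \(\mm[\gamma_h]\to d\nu\) weakly.
		\item There are functions \(\mathsf e_h\) that converge to \(\nu^{-1}\) in \(C^\infty_{\rm loc}[0,\nu(M))\) such that
		\[
			\lambda_j=\mathsf e_h(hj)+\mcO(h^\infty),\qquad |B_j|\le e^{-c/h},\qquad \mm[\gamma_h](B_j)=h\kappa_j.
		\]
		Here \(\kappa_j=1\), except that \(\kappa_0=\frac12\) when \(p=3\). In particular \(\lambda_{j+1}-\lambda_j\asymp h\).
		\item For each \(\delta>0\),
		\[
			\sum_{b_k>M+\delta}\Big(b_k(b_k-a_k)+\max_{[a_k,b_k]}\gamma_h\Big)=\mcO(h^5).
		\]
	\end{enumerate}
\end{lem}

The proof is in Appendix~\ref{sec:appendix}. By part (c) and \eqref{trace}, \(q\) is bounded uniformly in \((h,x,\tau)\). So are \(R\) and \(1/R\) for each fixed \(\lambda\notin[0,\infty)\). If also \(|\lambda|\ge2M+4\), then
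\begin{equation}\label{expansion}
	R=\sqrt{-\lambda}\,\Big(1-\frac q{2\lambda}+\mcO(|\lambda|^{-2})\Big)+o(1),
\end{equation}
uniformly in \((x,\tau)\).

We now define the phases. Let \(\mcG(\lambda,\mu)\) be the Green function of \(\C\setminus\Sigma\) and let \(\omega(\mu,\cdot)\) be its harmonic measure. For \(\mu\in\Sigma\) we set \(\mcG(\cdot,\mu)=0\) and \(\omega(\mu,\cdot)=\delta_\mu\). Then \(\mm[\mcG(\cdot,\mu)]=\omega(\mu,\cdot)-\delta_\mu\) for every \(\mu\).

\begin{defn}
	With \(\mu_k\) and \(\sigma_k\) evaluated at \((x,\tau)\), set
	\[
		U_{x,\tau}(\lambda)=\frac h2\sum_k\sigma_k\mcG(\lambda,\mu_k),\qquad
		\vartheta_j(x,\tau)=\frac12\sum_k\sigma_k\,\omega(\mu_k,B_j),\qquad
		v_j=\frac{\mm[\Gamma_h](B_j)}{\mm[\gamma_h](B_j)}.
	\]
\end{defn}

The next proposition is the linearization of the flow by the Abel map, in the form used in \cite{sy}. It also shows that \(U_{x,\tau}\) measures how far the solution is from being spatially uniform.

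\begin{prop}
	For all \((x,\tau)\),
	\begin{align}
		\Phi(x,\tau,\cdot)&=x\gamma_h+\tau\Gamma_h+U_{x,\tau}-U_{0,0},\label{Phi}\\
		\vartheta_j(x,\tau)&\equiv\vartheta_j(0,0)-\kappa_j(x+v_j\tau)\pmod1.\label{abel}
	\end{align}
\end{prop}

\begin{proof}
	By (F2), the difference of the two sides of \eqref{Phi} is bounded, harmonic off \(\Sigma\) and zero on \(\Sigma\). It therefore vanishes. The mass \(\mm[\Phi](B_j)\) is \(h/2\) times the winding number of \(\psi_-/\psi_+\) along a small loop around \(B_j\). Taking Riesz masses in \eqref{Phi} thus gives \eqref{abel} modulo \(\frac12\).

	A sign \(\sigma_k\) can change only when \(\mu_k\in\Sigma\), and then \(\omega(\mu_k,B_j)\) is \(0\) or \(1\). Hence \(\vartheta_j\) is continuous modulo \(1\). Since \eqref{abel} holds at \((0,0)\), it holds everywhere.
\end{proof}

\section{Preparatory Estimates}\label{sec:estimates}

Cut \([b_0,\infty)\) at the midpoints of the gaps, and let \(D_j\) be the piece that contains \(B_j\). We call \(D_j\) a \emph{cell}. Near \(B_j\), the charges in all the other cells act like a constant potential.

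\begin{lem}\label{lem:local}
	Let \(F_h\) be differences of subharmonic functions that are bounded in \(L^1_{\rm loc}(\C)\) and converge to \(F\) locally uniformly off \([0,\infty)\). Suppose that \(\mm[F_h]\) is carried by \([b_0,\infty)\) and has total variation \(\mcO(h)\) on each cell. Then \(F\) extends continuously to \(\{\re\lambda<M\}\), the measures \(\mm[F_h]\) converge weakly to \(\mm[F]\) there, and
	\begin{equation}\label{local}
		F_h(\lambda)=F(\lambda_j)+\int_{D_j}\log|\lambda-s|\,d\mm[F_h](s)+o(1)\qquad\text{for }|\lambda-\lambda_j|\le h^2.
	\end{equation}
\end{lem}

The proof is in Appendix~\ref{sec:appendix}. Let \(\rho_j\) be the equilibrium measure of the interval \(B_j\), and put
\[
	Z_j=h\log\frac4{|B_j|},\qquad w_j(s)=\frac h{Z_j}\int\log\frac1{|\lambda-s|}\,d\rho_j(\lambda).
\]
Then \(w_j=1\) on \(B_j\), and \(0\le w_j\le1\) on \(D_j\). If \(F_h\) vanishes on \(B_j\), integrating \eqref{local} against \(\rho_j\) gives
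\begin{equation}\label{balance}
	F(\lambda_j)=\frac{Z_j}h\int_{D_j}w_j\,d\mm[F_h]+o(1).
\end{equation}
Taking \(F_h=\gamma_h\) in \eqref{balance} and in \eqref{local}, we obtain
\begin{equation}\label{width}
	\kappa_jZ_j=\gamma(\lambda_j)+o(1),\qquad \gamma_h\ge c\quad\text{on the circle }|\lambda-\lambda_j|=h^2.
\end{equation}

All our limits will be identified by the following maximum principle.

\begin{lem}\label{lem:max}
	Let \(F\) be bounded and continuous on \(\C\setminus\{M\}\), harmonic off \([0,\infty)\), and zero on \((M,\infty)\). If \(\mm[F]\ge0\) on \(\{\lambda\in(0,M):F(\lambda)>0\}\), then \(F\le0\).
\end{lem}

\begin{proof}
	The function \(\max(F,0)\) is bounded and subharmonic on \(\C\setminus\{0,M\}\). The two singularities are removable, so it is constant. It vanishes on \((M,\infty)\).
\end{proof}

To follow the phases \eqref{abel} up to time \(h^{-K}\), we need all finite differences of the speeds. Write \((Df)_j=(f_{j+1}-f_j)/h\). We write \(f_j\Rightarrow f\) if \((D^rf)_j-f^{(r)}(hj)\to0\) for every \(r\ge0\), uniformly for \(hj\) in compact subsets of \((0,\nu(M))\).

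\begin{prop}\label{prop:speeds}
	We have \(|v_j|\le C\) for all \(B_j\subset(-\infty,M+1)\). There is a continuous function \(v\) on \([0,\nu(M))\), depending only on \(W\), such that \(v_j=v(hj)+o(1)\) and \(v_j\Rightarrow v\). The function \(v\) is real analytic on \((0,\nu(M))\) and is not a polynomial.
\end{prop}

\begin{proof}
	\emph{Step 1: a bound.} Fix a large \(r_0\). There are \(\mcO(1/h)\) gaps in any bounded interval. By Lemma~\ref{lem:spectrum}(c), we can therefore choose \(r\in[r_0,r_0+1]\) so that the circle \(|\lambda-b_0|=r\) stays at distance at least \(h^2\) from every gap. On this circle write \eqref{trace} as \(R=ze^f\), with \(z=\sqrt{b_0-\lambda}\). Then
	\[
		|f|\le\frac Cr+o(1),\qquad |\im f|\le|\im\lambda|\Big(\frac C{r^2}+o(1)\Big),\qquad |\im\lambda|\le2\sqrt r\,\re z ,
	\]
	with \(C\) independent of \(r_0\). For large \(r_0\) and small \(h\), it follows that \(\frac12\re z\le\re R\le2\re z\) and that \(|\re[(2q+4\lambda)R]|\le C_{r_0}\re z\).

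	For non-real \(\lambda\), the function \(U_{x,\tau}(\lambda)\) is bounded in \((x,\tau)\). By \eqref{dPhi} and \eqref{Phi}, \(\Gamma_h\) is therefore the time average of \(\re[(2q+4\lambda)R]\), just as \(\gamma_h\) is the space average of \(\re R\). Thus \(|\Gamma_h|\le2C_{r_0}\gamma_h\) on the circle, and by the maximum principle also inside it. There the functions \(2C_{r_0}\gamma_h\pm\Gamma_h\) are non-negative, vanish on \(\Sigma\) and are harmonic off \(\Sigma\), so they are subharmonic. Hence \(|\mm[\Gamma_h]|\le2C_{r_0}\mm[\gamma_h]\), which bounds \(v_j\).

	\emph{Step 2: the limit.} Along a subsequence, \(\Gamma_h\to\Gamma\) locally uniformly off \([0,\infty)\), and \(|\Gamma|\le C\gamma\) on each bounded set. By this bound and Lemma~\ref{lem:local}, \(\Gamma\) is continuous on \(\C\) and vanishes on \([M,\infty)\). From \eqref{balance} and \eqref{width} we get \(v_j=\Gamma(\lambda_j)/\gamma(\lambda_j)+o(1)\). So there is a continuous function \(v\) with
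	\begin{equation}\label{gas}
		\Gamma=v(\nu)\,\gamma,\qquad \mm[\Gamma]=v(\nu)\,d\nu\qquad\text{on }[0,M).
	\end{equation}
	Averaging in time and using \eqref{expansion}, we also find that
	\begin{equation}\label{Gamma-infinity}
		\Gamma=4\re\big(\lambda\sqrt{-\lambda}\,\big)+\mcO(1)\qquad\text{as }\lambda\to\infty .
	\end{equation}
	The difference \(F\) of two such limits is bounded and satisfies \(\mm[F]=(F/\gamma)\,d\nu\) on \((0,M)\). Lemma~\ref{lem:max}, applied to \(\pm F\), shows that \(F=0\). Thus \(\Gamma\) and \(v\) depend only on \(W\), and no subsequence is needed.

	\emph{Step 3: finite differences.} Fix a compact interval \(I\subset(0,M)\). In this step, sums run over those \(i\) for which \(B_i\) meets \(I\). Say that an \(h\)-dependent sequence \(f\) is of \emph{class} \(r\) if \(f,Df,\dots,D^rf\) are bounded in the norm \((h\sum_j|f_j|^2)^{1/2}\), uniformly in \(h\), whenever \(hj\) is restricted to a compact subset of the interior of \(\nu(I)\). Call \(f\) \emph{smooth} if it is of every class. All difference quotients of a smooth sequence are locally uniformly bounded, by the discrete Sobolev inequality. Define
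	\[
		(\mathcal Tf)_j=h\sum_if_i\log\big(h\max(|i-j|,1)\big).
	\]
	The operator \(D\mathcal T\) is a convolution with kernel \((l+\frac12)^{-1}+\mcO((1+|l|)^{-2})\). By Hilbert's inequality it is bounded on \(\ell^2\), uniformly in \(h\). It follows that if \(f\) is bounded and of class \(r\), then \(\mathcal Tf\) is of class \(r+1\). Indeed, split \(f\) with a smooth cutoff. On the near part, \(\mathcal T\) commutes with \(D\). The far part is summed against a smooth kernel.

	Let \(H_h\) be \(\Gamma_h\) minus the logarithmic potential of its Riesz measure on the components that meet \(I\). It is harmonic and bounded in \(L^1\) on the disc with diameter \(I\), so all its derivatives are locally bounded. Integrating \(\Gamma_h=0\) against \(\rho_j\) gives
	\[
		Z_jv_j=h\sum_{i\ne j}v_i\log|\lambda_i-\lambda_j|+H_h(\lambda_j)+\mcO(h^\infty).
	\]
	By Lemma~\ref{lem:spectrum}(b),
	\[
		\log|\lambda_i-\lambda_j|=\log|h(i-j)|+k_h(hi,hj)+\mcO(h^\infty),\qquad
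		k_h(s,s')=\log\frac{\mathsf e_h(s)-\mathsf e_h(s')}{s-s'},
	\]
	and all derivatives of \(k_h\) are bounded uniformly in \(h\). Put \(\tilde Z_j=Z_j+h\log h+hk_h(hj,hj)\). We have shown that \(\tilde Z_jv_j-(\mathcal Tv)_j\) is smooth.

	The same computation with \(\gamma_h\) in place of \(\Gamma_h\) shows that \(\tilde Z-\mathcal T1\) is smooth. So \(\tilde Z\) is smooth, and \(\tilde Z\ge c\) by \eqref{width}. The sequence \(v_j\) is bounded, and by induction it is of every class. Since \(I\) is arbitrary, \(v\) is \(C^\infty\) in the open interval and \(v_j\Rightarrow v\).

	\emph{Step 4: analyticity.} If \(P\) is analytic near \([s_0,s_1]\) and \(s_0<\lambda<s_1\), then integration by parts gives
	\begin{multline}\label{parts}
		\int_{s_0}^{s_1}\log|\lambda-s|\,dP(s)=\big(P(s_1)-P(\lambda)\big)\log(s_1-\lambda)\\
		+\big(P(\lambda)-P(s_0)\big)\log(\lambda-s_0)-\int_{s_0}^{s_1}\frac{P(s)-P(\lambda)}{s-\lambda}\,ds.
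	\end{multline}
	Taking \(P=\nu\) shows that \(\gamma\) is real analytic on \((0,M)\). Write \(\Gamma=\re Q\) with \(Q\) holomorphic in the upper half-plane. Since \(\mm[\Gamma]\) has a smooth density on \((0,M)\), the function \(Q\) is \(C^1\) up to that interval. Since \(\Gamma(\bar\lambda)=\Gamma(\lambda)\), equation \eqref{gas} says that
	\[
		\re\Big(iQ'-\frac{\pi\nu'}\gamma\,Q\Big)=0\qquad\text{on }(0,M).
	\]
	Continue the coefficient \(\pi\nu'/\gamma\) analytically off the real axis. By Schwarz reflection, the function in parentheses extends holomorphically across \((0,M)\). Then \(Q\) extends too, because it solves a linear differential equation with holomorphic coefficients. Hence \(\Gamma/\gamma\) is real analytic on \((0,M)\), and so \(v\) is real analytic.

	\emph{Step 5: \(v\) is not a polynomial.} Suppose that it is. Then \(P(\lambda)=\int_0^\lambda v(\nu)\,d\nu\) continues analytically across \(0\). By \eqref{parts} with \(s_0=0\), for small \(\lambda>0\) the functions \(\Gamma-P\log\lambda\) and \(\gamma-\nu\log\lambda\) agree with functions that are analytic at \(0\). By \eqref{gas}, the same is true of \((P-v(\nu)\nu)\log\lambda\). This forces \(P=v(\nu)\nu\). Differentiating gives \(v'(\nu)\nu'\nu=0\), so \(v\) is a constant.

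	By \eqref{gas}, \(\Gamma-v\gamma\) is then harmonic across \((0,M)\) and vanishes on that interval. It is therefore odd under complex conjugation near the interval. It is also even, so \(\Gamma=v\gamma\) everywhere. This contradicts \eqref{Gamma-infinity}.
\end{proof}

The soliton heuristic for the recurrence treats \(v\) as an affine function. Step 5 shows that this is not exact for any profile in our class. We distinguish two kinds of times.

\begin{defn}
	A family of times \(\tau_h\) is \emph{mixing} if
	\[
		h\sum_{hj\in I}e^{2\pi ikv_j\tau_h}\to0
	\]
	for every integer \(k\ne0\) and every compact interval \(I\subset(0,\nu(M))\). It is \emph{returning} if \(\kappa_jv_j\tau_h\equiv o(1)\pmod1\).
\end{defn}

\begin{lem}\label{lem:mixing}
	If \(\tau_h\to\infty\) and \(\tau_h\le h^{-K}\) for some \(K\), then \(\tau_h\) is mixing. If \(I_h\) are any time intervals with \(|I_h|\to\infty\), then there are sets \(I_h'\subset I_h\) with \(|I_h'|/|I_h|\to1\) such that every family \(\tau_h\in I_h'\) is mixing.
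\end{lem}

The proof is in Appendix~\ref{sec:appendix}. We next relate the phases to the function \(U_{x,\tau}\). There is no restriction on the size of \(\tau\).

\begin{prop}\label{prop:U}
	Let \((x,\tau)=(x_h,\tau_h)\) be arbitrary. Along a subsequence, \(U_{x,\tau}\) converges locally uniformly off \([0,\infty)\). Any such limit \(U\) extends to a bounded continuous function on \(\C\setminus\{M\}\) that vanishes on \((M,\infty)\). Put
	\[
		\phi_j=\phi_j(x,\tau)=\vartheta_j(x,\tau)-\kappa_j\frac{U(\lambda_j)}{\gamma(\lambda_j)},\qquad
		n_j=\phi_j-\frac12\sum_{\mu_k\in D_j}\sigma_k .
	\]
	Then
	\begin{equation}\label{cell}
		\phi_j=\frac12\sum_{\mu_k\in D_j}\sigma_kw_j(\mu_k)+o(1),
	\end{equation}
	and, weakly on \((0,M)\),
	\begin{equation}\label{charge}
		h\sum_jn_j\delta_{\lambda_j}\to\mm[U]-\frac U\gamma\,d\nu.
	\end{equation}
\end{prop}

\begin{proof}
	The set \(\Sigma'=\Sigma\cap[M+2,M+3]\) has length at least \(\frac12\), and so has capacity at least \(\frac18\). Let \(\mcG'\) and \(\omega'\) be the Green function and harmonic measure of its complement. From
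	\[
		\mcG'(\lambda,\mu)=\log\frac1{|\lambda-\mu|}+\int\log|\lambda-s|\,\omega'(\mu,ds)+\mcG'(\infty,\mu)
	\]
	we obtain, for all \(\lambda\) and for \(\mu\) in a bounded set,
	\begin{equation}\label{green}
		\mcG(\lambda,\mu)\le\mcG'(\lambda,\mu)\le C+\log^+\frac1{|\lambda-\mu|}.
	\end{equation}
	The unit disc about \(\lambda_j\) misses \(\Sigma'\), so \(\mcG'(\cdot,\lambda_j)\ge c/h\) on \(B_j\). The maximum principle now gives
	\begin{equation}\label{harmonic}
		\omega(\mu,B_j)\le Ch\Big(1+\log^+\frac1{|\mu-\lambda_j|}\Big).
	\end{equation}

	Fix \(\delta\in(0,1)\). We first discard the terms with \(\mu_k>M+\delta\). Let \(\lambda\) range over a compact subset of \(\C\setminus[0,\infty)\). On a fixed small circle about \(\lambda\) we have \(\mcG(\lambda,\cdot)\le C\) and \(\gamma_h\ge c\), so \(\mcG(\lambda,\cdot)\le C\gamma_h\) outside it. In the same way, \eqref{width} gives \(\omega(\cdot,B_j)\le C\gamma_h\) outside the circle of radius \(h^2\) about \(\lambda_j\). By Lemma~\ref{lem:spectrum}(c), the discarded terms contribute \(o(1)\) to \(U_{x,\tau}(\lambda)\) and to \(\vartheta_j\).

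	Let \(F_h\) be what remains of \(U_{x,\tau}\). There is a band between any two of the points \(\mu_k\), so weak limits of \(\frac h2\sum\delta_{\mu_k}\) are at most \(d\nu\). By \eqref{green}, the functions \(F_h\) are bounded in \(L^1_{\rm loc}\), and they form a normal family off \([0,\infty)\). Any limit satisfies
	\[
		|U(\lambda)|\le\int_0^{M+1}\Big(C+\log^+\frac1{|\lambda-s|}\Big)\,d\nu(s)\le C',
	\]
	because \(\nu\) is H\"older continuous. On a small disc centered on \((M+\delta,\infty)\), the functions \(F_h\) are uniformly bounded and harmonic in both half-discs. They vanish on the diameter outside a set of length \(\mcO(h^5)\). Hence \(U\) tends to zero on the diameter. Since \(\delta\) is arbitrary, \(U\) vanishes continuously on \((M,\infty)\).

	A cell contains at most two of the points \(\mu_k\). Together with \eqref{harmonic} and the spacing of the cells, this gives \(\sum_k\omega(\mu_k,B_j)\le C\). On \(D_j\), the measure \(\mm[F_h]\) therefore has total variation \(\mcO(h)\). It is the sum of a measure on \(B_j\) with mass \(h(\vartheta_j+o(1))\) and of the atoms \(-\frac h2\sigma_k\delta_{\mu_k}\) with \(\mu_k\in D_j\). So Lemma~\ref{lem:local} applies and gives the continuity of \(U\). Equations \eqref{balance} and \eqref{width} become \eqref{cell}. Finally,
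	\[
		\mm[F_h](D_j)=h\Big(n_j+\kappa_j\frac{U(\lambda_j)}{\gamma(\lambda_j)}+o(1)\Big),
	\]
	and \eqref{charge} follows from the weak convergence of \(\mm[F_h]\).
\end{proof}

We will use three consequences of \eqref{cell}. Call a cell \emph{empty}, \emph{single} or \emph{double} according to the number of points \(\mu_k\) that it contains.
\begin{enumerate}[label=(C\arabic*),leftmargin=*]
	\item In an empty cell, \(\phi_j=o(1)\). Any \(l\) consecutive cells contain at most \(l+1\) points, so among them the double cells outnumber the empty ones by at most one.
	\item Suppose that \(D_j\) is single and that \(\dist(\phi_j,\Z)\) exceeds the error in \eqref{cell}. Then \(\phi_j\) has the sign of \(\sigma_k\), and \(|\phi_j|<1\). Hence \(n_j=\phi_j-\lfloor\phi_j\rfloor-\frac12\).
	\item Suppose that \(D_j\) is single and that \(\dist(\mu_k,B_j)\le e^{-c/h}\). Then \(w_j(\mu_k)\) is bounded below, by \eqref{width}. Hence \(\dist(\phi_j,\Z)\) is bounded below.
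\end{enumerate}

It remains to locate the initial phases. Pass to a subsequence along which \(U_{0,0}\to U^0\). For fixed \(x\), equation \eqref{Phi} and Lemma~\ref{lem:spectrum}(a) show that \(U_{x,0}\) tends to \(U^0+\int_0^x\re\sqrt{W-\lambda}-x\gamma\). By continuity this formula for the limit also holds on \([0,M)\). With \eqref{abel}, it gives
\begin{equation}\label{sweep}
	\phi_j(x,0)\equiv\phi_j(0,0)-\frac{\kappa_j}{\gamma(\lambda_j)}\int_0^x\sqrt{(W-\lambda_j)_+}\pmod1.
\end{equation}

\begin{lem}\label{lem:initial}
	We have \(\phi_j(0,0)\equiv o(1)\pmod1\), uniformly for \(\lambda_j\) in compact subsets of \((0,M)\).
\end{lem}

\begin{proof}
	Otherwise, along a subsequence, \(\lambda_j\to\lambda_*\in(0,M)\) and \(\phi_j(0,0)\) tends to a non-zero limit modulo \(1\). As \(x\) crosses \(\{x\in(0,1):W(x)>\lambda_*\}\), the integral \(\int_0^x\sqrt{(W-\lambda_*)_+}\) takes every value in \((0,\gamma(\lambda_*))\). By \eqref{sweep}, there are \(x\) and \(\delta>0\) with \(W(x)>\lambda_*+4\delta\) and \(\phi_j(x,0)\to0\) modulo \(1\).

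	The function \(Y=(\lambda_*+3\delta-W)_+\) vanishes near \(x\). For real \(\lambda\) with \(|\lambda-\lambda_*|\le\delta\), let \(\mathcal R=(L+Y-\lambda)^{-1}\) at time zero. The potential \(q+Y-\lambda\) lies between two positive constants. By comparison with constant potentials, \(\mathcal R(x,x)\ge c/h\) and \(0\le\mathcal R(x,x')\le Ch^{-1}e^{-c|x-x'|/h}\). The identity
	\[
		(L-\lambda)^{-1}=\mathcal R+\mathcal RY\mathcal R+\mathcal RY(L-\lambda)^{-1}Y\mathcal R
	\]
	now shows that \((L-\lambda)^{-1}(x,x)>0\) when \(\dist(\lambda,\Sigma)\ge e^{-c'/h}\), for a small \(c'>0\).

	By (F3), this kernel is negative for \(\lambda\in(a_k,\mu_k)\). Hence \(\mu_k(x,0)\le a_k+e^{-c'/h}\) in both gaps adjacent to \(B_j\). So \(D_j\) is single and its point is exponentially close to \(B_j\). This contradicts (C3).
\end{proof}

\section{Long-time limit of the modulation equations}\label{sec:limit}

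We first identify the limit of \(U_{x,\tau}\) at mixing times and at returning times.

\begin{prop}\label{prop:main}
	Let \(x_h\) be arbitrary. If \(\tau_h\) is mixing, then \(U_{x_h,\tau_h}\to0\). If \(\tau_h\) is returning, then \(U_{x_h,\tau_h}-U_{x_h,0}\to0\). Both limits are locally uniform off \([0,\infty)\).
\end{prop}

\begin{proof}
	By periodicity and compactness we may assume that \(x_h\to x\), \(U_{0,0}\to U^0\) and \(U_{x_h,\tau_h}\to U\). Put \(\theta=U^0/\gamma-x\) and \(\phi=\theta-U/\gamma\). These functions are continuous on \((0,M)\). By \eqref{abel} and Lemma~\ref{lem:initial},
	\begin{equation}\label{phases}
		\phi_j(x_h,\tau_h)\equiv\phi(\lambda_j)-v_j\tau_h+o(1)\pmod1
	\end{equation}
	on compact subsets of \((0,M)\).

	Suppose that \(\tau_h\) is mixing, and consider the indices \(j\) with \(\lambda_j\) in a compact subinterval of \((0,M)\). By \eqref{phases}, the continuity of \(\phi\) and Weyl's criterion, the numbers \(\phi_j\) become equidistributed modulo \(1\). By (C1), only \(o(1/h)\) of the cells are empty or double. So (C2) applies to all but \(o(1/h)\) of them. The numbers \(n_j\) are bounded, and \(s-\lfloor s\rfloor-\frac12\) has mean zero, so \(h\sum n_j\to0\). Equation \eqref{charge} becomes \(\mm[U]=(U/\gamma)\,d\nu\) on \((0,M)\). Lemma~\ref{lem:max}, applied to \(\pm U\), gives \(U=0\).

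	Now suppose that \(\tau_h\) is returning, so that \(\phi_j\equiv\phi(\lambda_j)+o(1)\). Write \(\mm[U]=\varrho\,d\nu\) on \((0,M)\). By \eqref{cell}, \(|n_j|\) is at most half the number of points in \(D_j\), up to \(o(1)\). Hence \(|\varrho-U/\gamma|\le\frac12\) almost everywhere, by (C1) and \eqref{charge}. On a compact interval where \(\phi\notin\Z\), there is no empty cell and at most one double cell. There (C2) gives \(\varrho-U/\gamma=\phi-\lfloor\phi\rfloor-\frac12\). Together these statements give
	\[
		\theta-\lfloor\phi\rfloor-\tfrac12\le\varrho\le\theta-\lceil\phi\rceil+\tfrac12\qquad\text{almost everywhere on }(0,M).
	\]
	The zero time is also returning. So the limit \(\tilde U\) of \(U_{x_h,0}\) satisfies the same inequalities, with the same \(\theta\) and with its own \(\tilde\phi\) and \(\tilde\varrho\). Where \(U>\tilde U\) we have \(\phi<\tilde\phi\), hence \(\lfloor\phi\rfloor+1\le\lceil\tilde\phi\rceil\), and hence \(\varrho\ge\tilde\varrho\). Lemma~\ref{lem:max} gives \(U\le\tilde U\), and the reverse inequality follows by symmetry.
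\end{proof}

We state the first theorem in the original variables of \eqref{modulation}.

\begin{theorem}\label{thm:pde}
	Let Assumption~\ref{assum:profile} hold, and let \(g\) solve \eqref{modulation}. There are constants \(c_h\) and \(\xi_h\), with \(c_h\) convergent as \(h\to0\), for which the following is true. Set
	\[
		\bar g(x,\tau)=\begin{cases}\langle g_0\rangle,&p=2,\\[2pt]
		\langle|g_0|\rangle\,\sgn\cos(x+c_h\tau+\xi_h),&p=3,\end{cases}
	\]
	and let \(T_h\to\infty\) at any rate.
	\begin{enumerate}[label=\textup{(\roman*)}]
		\item For every \(K\),
		\[
			\lim_{h\to0}\ \sup_{T_h\le\tau\le h^{-K}}\|g(\cdot,\tau)-\bar g(\cdot,\tau)\|_*=0.
		\]
		\item Uniformly over all time windows,
		\[
			\lim_{h\to0}\ \sup_{\tau_0\ge0}\ \frac1{T_h}\int_{\tau_0}^{\tau_0+T_h}\|g(\cdot,\tau)-\bar g(\cdot,\tau)\|_*\,d\tau=0.
		\]
		\item For every \(\eta>0\) there is a \(C\) such that, for all small \(h\), we have \(\|g(\cdot,\tau)-g_0\|_{L^2}\le\eta\) at some time \(\tau\in[e^{1/h},e^{C/h}]\).
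	\end{enumerate}
\end{theorem}

\begin{proof}
	We work in the variables of Section~\ref{sec:setup}.

	\emph{Step 1: removing the truncation.} For each small \(h\), pass to a subsequence of the truncations along which \(\vartheta_0(0,0)\) converges modulo \(1\) and the finitely many bounded numbers \(v_j\) of the components below \(M\) converge. From now on, mixing and returning refer to these limiting speeds. Given any times \(\tau_h\ge0\), we choose the truncation so fine that \(\vartheta_0(0,0)\) and the \(v_j\) are within \(e^{-1/h}/(1+\tau_h)\) of their limits, and that \(|q-q^*|\le e^{-1/h}\) at time \(\tau_h\). We may then replace these numbers by their limits in everything above, and we keep the same notation for them.

	Fix \(\lambda<0\). By \eqref{dPhi}, \eqref{Phi} and Proposition~\ref{prop:main},
	\begin{equation}\label{R-limit}
		\int_x^{x'}R(s,\tau_h,\lambda)\,ds\to
		\begin{cases}(x'-x)\,\gamma(\lambda)&\text{if \(\tau_h\) is mixing},\\[2pt]
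		\int_x^{x'}\sqrt{W-\lambda}&\text{if \(\tau_h\) is returning}.\end{cases}
	\end{equation}
	By the resolvent identity, the corresponding function \(R^*\) for \(q^*\) differs from \(R\) by \(o(1)\) at time \(\tau_h\), uniformly in \(x\).

	\emph{Step 2: the KdV equation.} Insert \eqref{expansion} in \eqref{R-limit}, expand the right side for large \(|\lambda|\), and let \(\lambda\to-\infty\) after \(h\to0\). This shows that \(q^*(\cdot,\tau_h)\) converges weakly to \(\langle W\rangle\) at mixing times and to \(W\) at returning times. For \(p=2\) we conclude that \(\|g-\bar g\|_*\to0\) at mixing times. At returning times that also satisfy \(6m\tau_h\to0\) modulo \(1\), we get \(g\to g_0\) weakly. The \(L^2\) norm is conserved, so this convergence is strong.

	\emph{Step 3: the height of the kink.} Let \(p=3\), and let \(\Psi\) be the primitive of \(g\) that satisfies \(\Psi(x+1,\tau)=-\Psi(x,\tau)\). Then \(\partial_\tau\Psi=2g^3-h^2\partial_x^2g\). Two integrations by parts give
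	\[
		\int_0^2h^2(\partial_x^2g)\,e^{2\Psi/h}\,dx=\int_0^22g^3e^{2\Psi/h}\,dx,
	\]
	so \(\int_0^2e^{2\Psi/h}\,dx\) is conserved. Since \(\|g\|_{L^2}\) is conserved too, \(\Psi\) is uniformly H\"older continuous in \(x\) with exponent \(\frac12\). The conserved integral therefore lies between \(ch^2e^{2\max\Psi/h}\) and \(2e^{2\max\Psi/h}\). Hence, uniformly in \(\tau\),
	\begin{equation}\label{height}
		\max_x\Psi(x,\tau)=\max_x\Psi(x,0)+o(1)=\tfrac12\gamma(0)+o(1),
	\end{equation}
	where \(\gamma(0)=\langle|g_0|\rangle\).

	The positive periodic function \(\psi_0=e^{\Psi/h}\) satisfies \(-h^2\partial_x^2\psi_0+q^*\psi_0=0\). For \(\lambda<0\), let \(\psi^*_\pm>0\) be solutions for the potential \(q^*\) that decay at \(\pm\infty\). The Wronskians \(\psi_0\partial_x\psi_\pm^*-\psi_\pm^*\partial_x\psi_0\) are increasing and vanish at \(\pm\infty\), respectively. Thus
	\[
		h\partial_x\log\psi_+^*\le g\le h\partial_x\log\psi_-^*.
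	\]
	The two bounds differ by \(2R^*\). Their sum is \(-h\partial_x\log R^*\), because \(R^*\psi_+^*\psi_-^*\) is independent of \(x\). So \(|g+\frac h2\partial_x\log R^*|\le R^*\). Since \(\log R^*\) is bounded at time \(\tau_h\), we get
	\[
		|\Psi(x',\tau_h)-\Psi(x,\tau_h)|\le\int_x^{x'}R^*(s,\tau_h,\lambda)\,ds+\mcO(h)\qquad\text{for }x<x'.
	\]

	Let \(\Psi_*\) be a uniform limit of \(\Psi(\cdot,\tau_h)\) along a subsequence. Use \eqref{R-limit} and then let \(\lambda\uparrow0\). We find that \(|\Psi_*'|\le\gamma(0)\) at mixing times and that \(|\Psi_*'|\le|g_0|\) at returning times. Both bounds have integral \(\gamma(0)\) over any unit interval. On the other hand, if \(x_*\) is a maximum point of \(\Psi_*\), then \(\Psi_*(x_*)-\Psi_*(x_*+1)=\gamma(0)\) by \eqref{height}. So the bounds are attained:
	\begin{equation}\label{square}
		\Psi_*'(x)=-\sgn\sin\big(\pi(x-x_*)\big)\times
		\begin{cases}\gamma(0)&\text{at mixing times},\\ |g_0(x)|&\text{at returning times}.\end{cases}
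	\end{equation}

	\emph{Step 4: the position of the kink.} We claim that if \(x_h\to x\) and \(\phi_0(x_h,\tau_h)\to0\) modulo \(1\), then \(x\) is a maximum point of \(\Psi_*\). Suppose that it is not. Take a cutoff \(\chi\) on \([x_h,x_h+2]\) that vanishes at the ends and equals \(1\) outside small fixed neighborhoods of them. The Rayleigh quotient of \(\chi\psi_0\) for the potential \(q^*\) is
	\[
		h^2\int(\chi')^2e^{2\Psi/h}\Big/\int\chi^2e^{2\Psi/h}\le e^{-c/h}.
	\]
	Since \(|q-q^*|\le e^{-1/h}\), and hence \(|b_0|\le e^{-1/h}\), the lowest Dirichlet eigenvalue \(\mu_1(x_h,\tau_h)\) is exponentially close to \(B_0\). No other \(\mu_k\) can lie in \(D_0\). This contradicts (C3) and proves the claim.

	At mixing times, take \(x_h=2\vartheta_0(0,0)-v_0\tau_h\) modulo \(2\). By \eqref{abel} and Proposition~\ref{prop:main}, \(\phi_0(x_h,\tau_h)\to0\) modulo \(1\). So \(x_*=\lim x_h\) in \eqref{square}. Therefore \(\|g-\bar g\|_*\to0\), where \(c_h=v_0\to v(0)\) and \(\xi_h=\frac\pi2-2\pi\vartheta_0(0,0)\).

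	At returning times we use \eqref{sweep} with \(j=0\). As \(x\) runs over \([0,2]\), its last term changes by \(1\). Along a subsequence there is thus a fixed \(x\) with \(\phi_0(x,0)\to0\) modulo \(1\). By \eqref{abel} and Proposition~\ref{prop:main}, also \(\phi_0(x,\tau_h)\to0\) modulo \(1\). Apply the claim at the times \(0\) and \(\tau_h\). It shows that \(x\) is a maximum point of both \(\Psi(\cdot,0)\) and \(\Psi_*\). Now \eqref{square} gives \(\Psi_*'=g_0\). So \(g(\cdot,\tau_h)\to g_0\) weakly, and hence in \(L^2\).

	\emph{Step 5: conclusion.} We have shown that \(\|g-\bar g\|_*\to0\) along every mixing family. This norm is also uniformly bounded, so (i) and (ii) follow from Lemma~\ref{lem:mixing}.

	If (iii) fails, there are \(\eta>0\), a sequence \(h\to0\) and numbers \(C_h\to\infty\) such that \(\|g-g_0\|_{L^2}>\eta\) throughout \([e^{1/h},e^{C_h/h}]\). There are at most \(C_0/h\) components of \(\Sigma\) below \(M\). Apply Dirichlet's theorem on simultaneous approximation to the corresponding numbers \(e^{1/h}v_j/2\), together with \(6me^{1/h}\) if \(p=2\). For any integer \(Q\ge2\) we obtain an integer \(1\le l\le Q^{C_0/h+1}\) whose products with all these numbers lie within \(1/Q\) of \(\Z\). Let \(Q\to\infty\) so slowly that \(\tau_h=le^{1/h}\le e^{C_h/h}\). These times are returning, so Steps 2 and 4 give a contradiction.
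\end{proof}

\section{Kinks and the recurrence of the FPUT}\label{sec:kinks}

We now return to the chain. The energy of its \(k\)th mode is
\[
	E_k=\frac12\dot Y_k^2+2\sin^2\Big(\frac{k\epsilon}2\Big)Y_k^2,\qquad Y_k=\sqrt{\frac2N}\sum_{n=1}^{N-1}y_n\sin(k\epsilon n).
\]
Let \(\Lambda(x)=\frac2\pi\arcsin(\sin x)\) be the triangle wave of height \(1\).

\begin{theorem}\label{thm:lattice}
	Let \(\eta>0\) and \(K\ge1\). There are positive constants \(T\), \(C\) and \(h_0\) with the following property. For each \(h\in(0,h_0)\) there is an \(N_0\) such that, if \(N\ge N_0\) and \(A\) is determined by \eqref{scaling}, then the solution of \eqref{chain}--\eqref{potential} exists for \(0\le t\le e^{C/h}N^3\) and satisfies the statements below.
	\begin{enumerate}[label=\textup{(\roman*)}]
		\item Let \(p=3\). There is an affine function \(s(t)\) such that, for \(Th^2N^3\le t\le h^{-K}N^3\),
		\[
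			\max_n\Big|y_n(t)-\frac A2\Big[\Lambda\big(\epsilon n+s(t)\big)+\Lambda\big(\epsilon n-s(t)\big)\Big]\Big|\le\eta A
		\]
		and
		\[
			\Big|\frac{E_k(t)}{E_1(0)}-\frac{64}{\pi^4k^2}\Big|\le\eta\qquad\text{for all odd }k\le K.
		\]
		Moreover, \(E_1(t)/E_1(0)\ge(16/\pi^2-1)^2-\eta\) for all \(0\le t\le e^{C/h}N^3\).
		\item Let \(p=2\). For \(Th^2N^3\le t\le h^{-K}N^3\) we have \(\max_n|y_n(t)|\le\eta A\), and \(E_k(t)\le\eta E_1(0)\) for all \(k\le K\).
		\item In both cases, \(E_1(t)\ge(1-\eta)E_1(0)\) at some time \(t\in[N^3,e^{C/h}N^3]\).
	\end{enumerate}
\end{theorem}

\begin{proof}
	Let \(g_0=\cos x\), and note that \(t=24\pi^{-3}h^2N^3\tau\). Fix \(h\) and a bounded interval of slow times, and let \(N\to\infty\). Summing the strains in Lemma~\ref{lem:lattice} and using \(a/\epsilon\sim A/2\), we get
	\begin{equation}\label{displacement}
		\frac{y_n(t)}A=\frac12\int_{-\epsilon n-\epsilon\bar ct}^{\epsilon n-\epsilon\bar ct}g(x,\tau)\,dx+o(1).
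	\end{equation}
	The energy \(E_k\) is \(N\) times the sum of the squared moduli of the \(k\)th Fourier coefficients of \(r_n\) and \(\dot y_n\) on the ring. Let \(\hat g_k\) be the Fourier coefficients of \(g\), so that \(\hat g_1(0)=\frac12\). For fixed \(k\), Lemma~\ref{lem:lattice} and the parallelogram law give
	\begin{equation}\label{modes}
		E_k(t)/E_1(0)=4|\hat g_k(\tau)|^2+o(1).
	\end{equation}
	Both limits are uniform on the time interval.

	In Theorem~\ref{thm:pde}(i) the rate \(T_h\) is arbitrary. So \(\|g-\bar g\|_*\) is as small as we wish for \(T\le\tau\le h^{-K-3}\), once \(T\) is large and \(h\) is small. For \(p=2\) we have \(\bar g=0\), and (ii) follows from \eqref{displacement} and \eqref{modes}. For \(p=3\) we have \(\bar g=\Lambda'(x+c_h\tau+\xi_h)\), whose odd Fourier coefficients have modulus \(4/(\pi^2k)\). This gives the first two estimates in (i), with \(s(t)=\epsilon\bar ct-c_h\tau-\xi_h\). Part (iii) follows from \eqref{modes} and Theorem~\ref{thm:pde}(iii).

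	For the last estimate in (i), write \(g=\sum_{k\text{ odd}}d_k\cos(kx+\varphi_k)\) with \(d_k\ge0\) and \(\sum d_k^2=1\). In the original variables, \eqref{height} says that the primitive of \(g\) with mean zero has maximum \(1+o(1)\) as \(h\to0\), uniformly in time. By the Cauchy-Schwarz inequality,
	\[
		1-o(1)\le\sum_{k\text{ odd}}\frac{d_k}k\le d_1+\Big(\frac{\pi^2}8-1\Big)^{1/2}(1-d_1^2)^{1/2}.
	\]
	Hence \(d_1\ge16/\pi^2-1-o(1)\), and we apply \eqref{modes} once more.
\end{proof}

The fractions in part (i) add up to \(8/\pi^2\). So about \(81\%\) of the energy is carried by the square waves, and the rest leaves every fixed set of modes. The reason is the conservation law \eqref{height}. The solitons spread uniformly around the ring in both chains, but in the soft \(\beta\)-chain each displacement wave must keep its height. A uniform state can do this only by changing sign at a kink and an antikink.

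Theorem~\ref{thm:lattice} does not conflict with the recurrences seen in computations. At \(|S|=100\), the larger of the two values shown for the mKdV equation in \cite{prc}, the number of solitons per half-period is about \(2/(\pi h)\approx5\). It is plausible that so few speeds stay close to an arithmetic progression over one recurrence time. The theorem says that the strength of these recurrences tends to zero as the number of solitons grows.

Our method gives no rate for this decay, and it leaves a gap between the superpolynomial lower bound and the exponential upper bound on the recurrence time. We take \(N\to\infty\) before \(h\to0\), so the theorem does not cover a fixed energy per particle. The case \(\beta>0\) is also not covered, since its Lax operator is not self-adjoint.

\appendix

\section{Proofs of lemmas}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
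	In this proof constants may depend on \(h\) and \(\tau_0\). Put \(b=\epsilon^2/h^2=a^{p-1}\), and write \(\bar c=1-\kappa b\), so that \(\kappa=0\) for \(p=2\) and \(\kappa=\frac18\) for \(p=3\). Let
	\[
		\delta f(x)=f(x+\tfrac\epsilon2)-f(x-\tfrac\epsilon2)=\epsilon f'(x)+\tfrac1{24}\epsilon^3f'''(x)+\mcO(\epsilon^5).
	\]
	If \(r_n\) is placed at \(\epsilon(n+\frac12)\) and \(u_n=\dot y_n\) at \(\epsilon n\), the chain reads \(\dot r=\delta u\), \(\dot u=\delta V'(r)\). We look for an approximate solution \(\bar r=a(F+G)\), \(\bar u=a(F-G)\) with \(F(x,t)=G(-x,t)\). Both equations then reduce to
	\begin{equation}\label{G-eqn}
		\partial_tG+\delta G-\frac b{4p}\,\delta\big((F+G)^p\big)=0.
	\end{equation}
	Take \(G=g(x_+,\tau)+b\,\zeta(x_+,x_-,\tau)\), where \(x_\pm=\pm x-\epsilon\bar ct\). Up to \(\mcO(\epsilon^5)\), the left side of \eqref{G-eqn} is \(\epsilon b\) times
	\[
		\Big[\frac1{24}\big(\partial_\tau g+h^2\partial_x^3g\big)+\kappa\,\partial_xg\Big](x_+)
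		-\frac1{4p}(\partial_{x_+}-\partial_{x_-})\big(g(x_+)+g(x_-)\big)^p-2\partial_{x_-}\zeta .
	\]
	We have \(\langle g\rangle=0\) and \(\langle g^2\rangle=\frac12\) at all times. By \eqref{modulation} and the choice of \(\kappa\), the sum of the terms without \(\zeta\) has mean zero in \(x_-\). A smooth \(\zeta\), periodic in \(x_+\) and \(x_-\), can therefore be chosen to cancel them. The residuals of \((\bar r,\bar u)\) are then \(\mcO(a\epsilon^5)\) pointwise, and so \(\mcO(a\epsilon^{9/2})\) in \(\ell^2\).

	Let \(\mcU=r-\bar r\) and \(\mcQ=u-\bar u\), and define
	\[
		\mcE=\sum_n\Big[\frac12\mcQ_n^2+V(\bar r_n+\mcU_n)-V(\bar r_n)-V'(\bar r_n)\,\mcU_n\Big].
	\]
	While \(\|\mcU\|_{\ell^\infty}\le a\), this is comparable to \(\|\mcU\|_{\ell^2}^2+\|\mcQ\|_{\ell^2}^2\). In \(\dot\mcE\), the terms that contain \(\delta\) cancel after a summation by parts. What remains are the residual terms and
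	\[
		\sum_n\big[V'(\bar r_n+\mcU_n)-V'(\bar r_n)-V''(\bar r_n)\,\mcU_n\big]\,\partial_t\bar r_n=\mcO(a^{p-1}\epsilon\,\mcE).
	\]
	Hence \(|\dot\mcE|\le C\epsilon^3(a\epsilon^{3/2}\mcE^{1/2}+\mcE)\). The terms \(ab\,\zeta\) are \(\mcO(a\epsilon^{3/2})\) in \(\ell^2\), and they are the only error at \(t=0\). Gronwall's inequality gives \(\mcE^{1/2}\le Ca\epsilon^{3/2}\) for \(0\le\tau\le\tau_0\). For small \(\epsilon\) this keeps \(\|\mcU\|_{\ell^\infty}<a\), so the solution and the estimate extend over the whole interval.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spectrum}]
	(a) The potentials \(X\mapsto q(x+hX,0)\) are uniformly bounded, and they are bounded below by \(-o(1)\). They converge locally uniformly to the constant \(W(x)\), uniformly in \(x\). By the resolvent identity and the exponential decay of the constant-coefficient Green function, their diagonal Green functions at \(X=0\) converge. This is the statement about \(R\), and integration in \(x\) gives \(\gamma_h\to\gamma\). Gronwall's inequality for \((\psi,h\partial_x\psi)\) gives \(0\le\gamma_h\le C(1+|\lambda|)\). So the convergence is locally uniform off \([0,\infty)\) and holds in \(L^1_{\rm loc}\), and the Riesz measures converge.

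	(b) We use the Bohr-Sommerfeld rule to all orders in the following form. Let \(W_1\) be smooth and real. Consider \(-h^2\partial_x^2+W+hW_1\) between two consecutive maxima of \(W\), with Dirichlet conditions, and let \(e_0<e_1<\cdots\) be its eigenvalues. There are functions \(\mathsf e_h\to\nu^{-1}\) in \(C^\infty_{\rm loc}[0,\nu(M))\) such that \(e_j=\mathsf e_h(hj)+\mcO(h^\infty)\) for \(e_j\le M'\). See \cite{hr,cdv}, and \cite{vn} for the inclusion of a non-degenerate minimum. By Agmon estimates \cite{hs}, these eigenvalues change by \(\mcO(e^{-c/h})\) when Neumann conditions are used instead.

	A period of length \(2\) contains two such wells. By Dirichlet-Neumann bracketing and Assumption~\ref{assum:gap}, the \(k\)th band lies within \(\mcO(e^{-c/h})\) of the \(k\)th number in the merged list of their eigenvalues. Since every second gap is closed, the bands touch in pairs. For \(p=2\) the pairing starts with the lowest band, and for \(p=3\) it starts with the next one. The eigenvalues of one well are at least \(ch\) apart, so the two bands of a pair come from different wells. It follows that \(B_j\) lies within \(\mcO(e^{-c/h})\) of the \(j\)th eigenvalue of a well that has the lowest eigenvalue. It consists of two bands, except that \(B_0\) is a single band when \(p=3\).

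	(c) For \(\lambda\ge M+\delta/2\), put \(\hbar=h/\sqrt\lambda\). At time zero the equation is \(\hbar^2\psi''+(1-q/\lambda)\psi=0\). Its coefficient is bounded in \(C^{20}\) and bounded below, uniformly in \(h\) and \(\lambda\). The WKB recursion gives a real \(2\)-periodic function \(P=\sqrt{1-q/\lambda}+\hbar^2P_1+\dots+\hbar^{10}P_5\) such that \(P^{-1/2}\exp(\pm\frac i\hbar\int P)\) solve the equation with its coefficient changed by \(\mcO(\hbar^{12})\). By variation of constants,
	\[
		\Delta=2\cos\Theta+\mcO(\hbar^{10}),\qquad \Theta=\frac1\hbar\int_0^2P\,dx\asymp\frac1\hbar,\qquad \frac{d\Theta}{d\lambda}\asymp\frac1{h\sqrt\lambda}.
	\]
	On a gap we therefore have \(\Theta=l\pi+\mcO(l^{-5})\) for an integer \(l\asymp\sqrt\lambda/h\). Each \(l\) belongs to at most one gap, since \(\Delta\) changes sign between consecutive gaps. This gap has length \(\mcO(h^2l^{-4})\), and \(\gamma_h=\frac h2\operatorname{arccosh}(|\Delta|/2)=\mcO(hl^{-5})\) on it. Summing over \(l\ge c/h\) gives the result.
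\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
	Take a disc centered at \(0\) with radius less than \(M\). On it, write \(F_h=P_h+H_h\), where \(P_h\) is the logarithmic potential of \(\mm[F_h]\) restricted to the cells that meet the disc. The cells have length comparable to \(h\). So along a subsequence these restrictions converge weakly to a measure with bounded density, and its potential is continuous. The functions \(H_h\) are harmonic and bounded in \(L^1\) on the disc, so a further subsequence converges locally uniformly. The sum of the two limits equals \(F\) off the real axis. This gives the continuous extension and identifies the limit of \(\mm[F_h]\).

	If \(|\lambda-\lambda_j|\le h^2\) and \(i\ne j\), then \(\dist(\lambda,D_i)\ge ch|i-j|\). The cells with \(0<|i-j|\le\delta/h\) thus contribute \(\mcO(\delta\log(1/\delta))\) to \(P_h(\lambda)\). On the more distant cells the kernels \(\log|\lambda-s|\) are equicontinuous, and weak convergence applies. Letting \(h\to0\) and then \(\delta\to0\) gives \eqref{local}.
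\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mixing}]
	We prove the following statement by induction on the integer \(K\ge1\). Let \(f_j\Rightarrow f\), where \(f\) is real analytic and not a polynomial. If \(\tau\to\infty\) and \(\tau=\mcO(h^{-K})\), then
	\[
		h\sum_{hj\in I}e^{2\pi i\tau f_j}\to0
	\]
	for every compact interval \(I\subset(0,\nu(M))\). By Proposition~\ref{prop:speeds}, the first part of the lemma is the case \(f_j=kv_j\). Passing to a subsequence, we may assume that \(h\tau\to s\in[0,\infty]\).

	Suppose that \(s<\infty\), which is always so when \(K=1\). Remove from \(I\) small neighborhoods of the finitely many points where \(f'=0\) or, if \(s>0\), where \(sf'\in\Z\). On the remaining intervals, the increments \(u_j=\tau(f_{j+1}-f_j)\) satisfy \(\dist(u_j,\Z)\ge ch\tau\) and \(|u_{j+1}-u_j|\le Ch^2\tau\). Write
	\[
		e^{2\pi i\tau f_j}=\frac{e^{2\pi i\tau f_{j+1}}-e^{2\pi i\tau f_j}}{e^{2\pi iu_j}-1}
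	\]
	and sum by parts. The sum over each remaining interval is \(\mcO(1/(h\tau))\), so it contributes \(\mcO(1/\tau)\) after multiplication by \(h\). The neighborhoods can be taken as small as we like, which settles this case.

	Suppose that \(s=\infty\). By van der Corput's inequality, it is enough to prove the statement for the phases \(\tau(f_{j+l}-f_j)\), for each fixed \(l\ge1\). These equal \((lh\tau)\tilde f_j\), where \(\tilde f_j\Rightarrow f'\). Since \(lh\tau\to\infty\) and \(lh\tau=\mcO(h^{1-K})\), the induction hypothesis applies.

	For the second part of the lemma, expand the square to get
	\[
		\frac1{|I_h|}\int_{I_h}\Big|h\sum_{hj\in I}e^{2\pi ikv_j\tau}\Big|^2d\tau
		\le h^2\sum_{hj,\,hl\in I}\min\Big(1,\frac1{|I_h|\,|v_j-v_l|}\Big).
	\]
	The right side tends to zero, because the level sets of \(v\) in \(I\) are finite. Enumerate the pairs \((k,I)\) in which \(I\) has rational endpoints, and let \(\mathcal S_h(\tau)\) be the sum of the corresponding squares with weights \(2^{-1},2^{-2},\dots\). Its average \(\varepsilon_h\) over \(I_h\) tends to zero. The sets \(I_h'=\{\tau\in I_h:\mathcal S_h(\tau)\le\sqrt{\varepsilon_h}\}\) have the required properties.
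\end{proof}

\begin{thebibliography}{99}

\bibitem{agg} A. Aggarwal, \emph{Asymptotic scattering relation for the Toda lattice}, arXiv:2503.08018.

\bibitem{bp} D. Bambusi and A. Ponno, \emph{On metastability in FPU}, Comm. Math. Phys. \textbf{264} (2006), 539--561.

\bibitem{cdv} Y. Colin de Verdi\`ere, \emph{Bohr-Sommerfeld rules to all orders}, Ann. Henri Poincar\'e \textbf{6} (2005), 925--936.

\bibitem{dbt} G. Deng, G. Biondini and S. Trillo, \emph{Small dispersion limit of the Korteweg-de Vries equation with periodic initial conditions and analytical description of the Zabusky-Kruskal experiment}, Physica D \textbf{333} (2016), 137--147.

\bibitem{el} G. A. El, \emph{The thermodynamic limit of the Whitham equations}, Phys. Lett. A \textbf{311} (2003), 374--383.

\bibitem{fput} E. Fermi, J. Pasta and S. Ulam, with computations by M. Tsingou, \emph{Studies of nonlinear problems I}, Los Alamos Report LA-1940, 1955.

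\bibitem{gh} F. Gesztesy and H. Holden, \emph{Soliton Equations and Their Algebro-Geometric Solutions, Vol.~I}, Cambridge University Press, 2003.

\bibitem{hr} B. Helffer and D. Robert, \emph{Puits de potentiel g\'en\'eralis\'es et asymptotique semi-classique}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{41} (1984), 291--331.

\bibitem{hs} B. Helffer and J. Sj\"ostrand, \emph{Multiple wells in the semi-classical limit I}, Comm. Partial Differential Equations \textbf{9} (1984), 337--408.

\bibitem{hj} Y. Hong and J. Jang, \emph{Long-time Korteweg-de Vries approximation for the Fermi-Pasta-Ulam-Tsingou system}, arXiv:2609.30668.

\bibitem{kappeler} T. Kappeler and J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.

\bibitem{kp} A. Khan and D. E. Pelinovsky, \emph{Long-time stability of small FPU solitary waves}, Discrete Contin. Dyn. Syst. \textbf{37} (2017), 2065--2075.

\bibitem{kt} A. Kuijlaars and A. Tovbis, \emph{On minimal energy solutions to certain classes of integral equations related to soliton gases for integrable systems}, Nonlinearity \textbf{34} (2021), 7227--7254.

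\bibitem{ll} P. D. Lax and C. D. Levermore, \emph{The small dispersion limit of the Korteweg-de Vries equation I, II, III}, Comm. Pure Appl. Math. \textbf{36} (1983).

\bibitem{lgl} C. Y. Lin, C. G. Goedde and S. Lichter, \emph{Scaling of the recurrence time in the cubic Fermi-Pasta-Ulam lattice}, Phys. Lett. A \textbf{229} (1997), 367--374.

\bibitem{mt} H. P. McKean and E. Trubowitz, \emph{Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points}, Comm. Pure Appl. Math. \textbf{29} (1976), 143--226.

\bibitem{nw} T. Norton and C. E. Wayne, \emph{Long-time approximations of small-amplitude, long-wavelength FPUT solutions}, arXiv:2306.14999.

\bibitem{prc} S. D. Pace, K. A. Reiss and D. K. Campbell, \emph{The \(\beta\) Fermi-Pasta-Ulam-Tsingou recurrence problem}, Chaos \textbf{29} (2019), 113107; arXiv:1908.00564.

\bibitem{sw} G. Schneider and C. E. Wayne, \emph{Counter-propagating waves on fluid surfaces and the continuum limit of the Fermi-Pasta-Ulam model}, Equadiff 99, World Scientific, 2000, 390--404.

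\bibitem{sy} M. Sodin and P. Yuditskii, \emph{Almost periodic Sturm-Liouville operators with Cantor homogeneous spectrum}, Comment. Math. Helv. \textbf{70} (1995), 639--658.

\bibitem{toda} M. Toda, \emph{Theory of Nonlinear Lattices}, 2nd ed., Springer, 1989.

\bibitem{ven} S. Venakides, \emph{The zero dispersion limit of the Korteweg-de Vries equation with periodic initial data}, Trans. Amer. Math. Soc. \textbf{301} (1987), 189--226.

\bibitem{vn} S. V\~u Ng\d{o}c, \emph{Syst\`emes int\'egrables semi-classiques: du local au global}, Panoramas et Synth\`eses \textbf{22}, Soci\'et\'e Math\'ematique de France, 2006.

\bibitem{zk} N. J. Zabusky and M. D. Kruskal, \emph{Interaction of ``solitons'' in a collisionless plasma and the recurrence of initial states}, Phys. Rev. Lett. \textbf{15} (1965), 240--243.

\end{thebibliography}

\end{document}
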